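\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}
\newcommand\cY{\mathcal Y}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Bun{\operatorname{Bun}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\GL{\operatorname{GL}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Fl{\operatorname{Fl}}

\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
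\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newenvironment{exa}{\medskip\noindent\textbf{Example}.}{\medskip}

\title{Nonabelian Hodge theory and the GW/Kronecker correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The GW/Kronecker correspondence equates Euler characteristics of quiver moduli with numbers of rational curves on a toric surface. We show that in the coprime case it comes from a diffeomorphism. The quiver moduli space has an anticanonical divisor of Euler characteristic zero, whose complement is diffeomorphic to the relative compactified Jacobian of the linear system in which the curves are counted. This is a special case of a nonabelian Hodge theorem for $q$-difference equations, which we prove in all dimensions, for any Newton polygon with coprime multiplicities and generic parameters. The proof uses no gauge theory. The two spaces are biholomorphic to fibres of one algebraic family, the first at $|q|<1$ and the second at a root of unity.
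\end{abstract}
\maketitle

\section{Introduction}
The complete bipartite quiver $K(l_1,l_2)$ has $l_1$ sources, $l_2$ sinks and one arrow from every source to every sink. Take coprime positive integers $a,b$ and ordered partitions $P_a,P_b$ of $a$ and $b$, of lengths $l_1$ and $l_2$. Their parts make up a dimension vector, whose stable representations have a smooth projective moduli space $\cM(P_a,P_b)$. Suppose it is not empty. Its dimension is then an even number $2g$.

The same partitions define a problem about curves in the weighted projective plane $\PP(a,b,1)$. Mark general points on two of the toric divisors. Consider the curves which pass through these points with multiplicities $P_a,P_b$, cross the third divisor once, and meet the boundary nowhere else. They form an affine space $H\cong\C^g$, and the invariant $N_{a,b}[(P_a,P_b)]$ of Gross, Pandharipande and Siebert \cite{gps} counts the rational ones. The refined GW/Kronecker correspondence of Reineke and Weist (\cite{rw} Section 9) reads
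\begin{equation}\label{KronGW}
\chi(\cM(P_a,P_b))=N_{a,b}[(P_a,P_b)].
\end{equation}
It refines an identity for the $m$-Kronecker quiver $K(m)$, obtained in \cite{gp} from \cite{gps} and \cite{rein}.

The proof of \eqref{KronGW} finds the two sides in the same wall-crossing formula. Gross and Pandharipande (\cite{gp} Section 3.5) and Reineke (\cite{rein} Section 6) asked for a geometric relation between the curves and the representations. Stoppa \cite{stoppa} approached this through the universal cover of $K(m)$, attaching sets of tropical curves to its finite subquivers. Later work matched the degeneration formulae on the two sides \cite{rsw} and extended the identity to many other quivers \cite{bouq,ab}. These results compare numbers, and leave open how the spaces are related.

Here we show that both sides of \eqref{KronGW} are the Euler characteristic of one manifold. Let $J\to H$ be the relative compactified Jacobian of the curves, taken after blowing up the marked points. We construct an anticanonical divisor $\Theta\subset\cM(P_a,P_b)$ such that
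\begin{equation}\label{slogan}
\cM(P_a,P_b)\setminus\Theta\ \text{ is diffeomorphic to }\ J,\qquad \chi(\Theta)=0.
\end{equation}
So a representation outside $\Theta$ corresponds to a curve of $H$ with a sheaf on it. Only the fibres of $J$ over rational curves have nonzero Euler characteristic, and \eqref{KronGW} follows in the same way as the Yau--Zaslow count on a K3 surface \cite{beau}. The statement \eqref{slogan} also holds for every even-dimensional coprime moduli space of $K(m)$, with a different toric surface. A version of the diffeomorphism holds for every dimension vector. See Corollaries \ref{quiverCor} and \ref{gwCor}.

The divisor $\Theta$ depends on an elliptic curve $E=\C^*/q^{\Z}$. A representation can be read as a recipe for an iterated extension of fixed stable bundles on $E$, and $\Theta$ is the locus where this extension is unstable. Thus the complement of $\Theta$ is a moduli space of bundles with two filtrations of ascending slope, one of which is trivial. Our main result, Theorem \ref{mainThm}, concerns all such moduli spaces: \emph{for any Newton polygon with coprime multiplicities and generic parameters, the moduli space of doubly filtered bundles on $E$ is diffeomorphic to the relative compactified Jacobian of the corresponding linear system.}

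Doubly filtered bundles are the monodromy data of $q$-difference equations. This statement is due to Kontsevich and Soibelman, and is proved as an equivalence of categories by Bridgeland and van der Put \cite{bvdp}, building on \cite{sauloy,vdpr}. Bousseau, Bridgeland and Giovenzana \cite{bbg} study the moduli spaces, and explain in their Section 1.6.1 that they should be the Betti spaces of a nonabelian Hodge theory. Theorem \ref{mainThm} supplies the biholomorphism between Betti and de Rham spaces, and the diffeomorphism with the Dolbeault space, which this picture calls for. Two earlier results are close to it. The Betti spaces of del Pezzo type are complements of elliptic curves in del Pezzo surfaces \cite{bbg}, and these are diffeomorphic to elliptic surfaces by Collins, Jacob and Lin \cite{cjl}. This concerns $g=1$. In arbitrary dimension, Mochizuki's Kobayashi--Hitchin correspondence \cite{moch} gives a bijection between isomorphism classes of objects. We know of no diffeomorphism in the literature beyond the case of surfaces.

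Our method is to put the moduli spaces of $q$-difference modules in an algebraic family and to avoid the value $q=1$. An algebraic family is topologically trivial over a Zariski open set, and every such set contains points where $q$ is a root of unity. At those points the modules are sheaves on spectral curves, twisted by an Azumaya algebra, and the twist turns out to be analytically trivial. The use of roots of unity is modelled on nonabelian Hodge theory in characteristic $p$ \cite{bb,groech,dcz}. The price is that the diffeomorphism depends on choices and is not explicit. Also, we recover the numerical correspondence only in the coprime case.

Section \ref{prelim} introduces the three moduli spaces: of sheaves on curves in \ref{preCurves}, of filtered bundles in \ref{preQuivers}, and of $q$-difference modules in \ref{preModules} and \ref{preFamily}. In section \ref{main} we compare the third with each of the other two, prove the main theorem, and apply it to quivers. Section \ref{monopoles} comments on the relation with monopoles.

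\section{Preliminary notions and results}\label{prelim}
\subsection{Seeds and curves}\label{preCurves}
A \emph{seed} is a list of primitive vectors $\rho_i=(r_i,e_i)\in\Z^2$, $1\le i\le n$, which span $\R^2$ and need not be distinct, together with positive integers $p_i$ such that
\[\sum_i p_i\rho_i=0,\qquad \gcd(p_1,\dots,p_n)=1.\]
We use coordinates in which every $r_i$ is nonzero, and put
\[I_0=\{i: r_i>0\},\quad I_\infty=\{i:r_i<0\},\quad \mu_i=e_i/r_i,\quad r=\sum_{i\in I_0}p_ir_i.\]
Choose integers $\alpha_i,\beta_i$, depending only on $\rho_i$, with $\alpha_ir_i+\beta_ie_i=1$. Let $\Pi\subset\Z^n$ be the finite set consisting of the vectors $p'\ne0,p$ with $0\le p_i'\le p_i$, and of the differences of two distinct standard basis vectors. No element of $\Pi$ is proportional to $p$.

On the torus $(\C^*)^2$ with coordinates $X,Y$, set $T_i=X^{\alpha_i}Y^{\beta_i}$ and $Z_i=X^{-e_i}Y^{r_i}$. Compactify the torus to a smooth projective toric surface whose fan contains the rays $\rho_i$. The divisor of $\rho_i$ has local equation $T_i=0$ and coordinate $Z_i$. We blow up the point $Z_i=\gamma_i$ on it, for each $i$, where
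\[\gamma\in\Gamma=\Big\{\gamma\in(\C^*)^n:\prod_i(-\gamma_i)^{p_i}=1\Big\},\qquad \prod_i\gamma_i^{p_i'}\neq\pm1\ \text{ for all }p'\in\Pi.\]
These inequalities define a dense open subset of the irreducible variety $\Gamma$. Let $\overline S$ be the blow-up, and $S$ the complement of the strict transform of the toric boundary.

The surface $S$ has trivial canonical bundle. It is the union of the torus and of disjoint affine lines $\ell_i$. Near $\ell_i=\{T_i=0\}$ it has coordinates $T_i$ and $w_i=(Z_i-\gamma_i)/T_i$. The function $X$ extends to a morphism $S\to\PP^1$, with divisor $\sum r_i\ell_i$. The exact sequence $\bigoplus H^1(\ell_i,\Z)\to H^3(S,\Z)\to H^3((\C^*)^2,\Z)$ shows that
\begin{equation}\label{H3}
H^3(S,\Z)=0.
\end{equation}

Let $H_\gamma$ be the set of effective divisors $C\subset S$ with complete support and $C\cdot\ell_i=p_i$ for all $i$. For any complete curve $C'\subset S$ we have $\prod(-\gamma_i)^{C'\cdot\ell_i}=1$, as one sees by comparing the coefficients of its equation at consecutive vertices of the Newton polygon. Hence \emph{every member of $H_\gamma$ is integral}.

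Suppose $H_\gamma$ is not empty. It consists of the members of one linear system on $\overline S$ which avoid the boundary. The line bundle is trivial on the boundary, so $H_\gamma$ is the complement of a hyperplane. Adjunction gives $\cO_C(C)\cong\omega_C$, whence $H_\gamma\cong\C^g$, with $g$ the arithmetic genus of $C$. Since $\omega_C$ is globally generated for $g>0$, the general member is smooth.

We write $J_\gamma\to H_\gamma$ for the relative compactified Jacobian. It parametrizes pairs $(C,\cL)$, with $\cL$ a torsion-free sheaf of rank one on $C$ of fixed Euler characteristic. The value chosen does not matter, since we can twist by the divisors $\ell_i$ and $\gcd(p_i)=1$. The curves are integral and locally planar, so the projective morphism $J_\gamma\to H_\gamma$ is flat with integral fibres of dimension $g$ \cite{aik}. Thus $J_\gamma$ is empty, or reduced and irreducible of dimension $2g$.

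\subsection{Quivers and filtered bundles}\label{preQuivers}
Let $E$ be an elliptic curve. For each $i$ choose a stable bundle $\cE_i$ on $E$ of rank $|r_i|$ and slope $\mu_i$, with $\cE_i\not\cong\cE_j$ if $\rho_i=\rho_j$ and $i\ne j$. We require that
\[\cG_0=\bigoplus_{i\in I_0}\cE_i^{\oplus p_i},\qquad \cG_\infty=\bigoplus_{i\in I_\infty}\cE_i^{\oplus p_i}\]
have the same determinant $\lambda$, and we grade these bundles by slope. A \emph{filtration of type $\cG_0$} is an increasing filtration by subbundles whose associated graded bundle is isomorphic to $\cG_0$. The subbundles have the smaller slopes, so the order is opposite to that of Harder and Narasimhan. We denote by $\cB$ the set of isomorphism classes of bundles equipped with a filtration of type $\cG_0$ and a filtration of type $\cG_\infty$. These objects are called boomerangs in \cite{bbg}.

Let $Q^0$ be the quiver with vertex set $I_0$ which has
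\[\det(\rho_i,\rho_j)=\dim\Ext^1(\cE_j,\cE_i)\]
arrows from $j$ to $i$ whenever $\mu_i<\mu_j$. Let $R^0$ be its space of representations of dimension vector $(p_i)$. The base change group $G^0=\prod_{i\in I_0}\GL(p_i)$ is the group of graded automorphisms of $\cG_0$. We define $R^\infty$ and $G^\infty$ in the same way. The following lemma generalizes the description of a two-step extension used in \cite{fo,pol}.

\begin{lem}\label{filtered}
There is a $G^0$-equivariant algebraic family $(\cE_\xi)_{\xi\in R^0}$ of filtered bundles with associated graded bundle $\cG_0$, with the following properties.
\begin{enumerate}
\item A filtered bundle, with an identification of its associated graded bundle with $\cG_0$, is uniquely isomorphic to a unique $\cE_\xi$. Both $\xi$ and the isomorphism depend holomorphically on parameters.
\item A subrepresentation $\xi'\subset\xi$ gives a subbundle $\cE_{\xi'}\subset\cE_\xi$.
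\item The image of the Kodaira--Spencer map $R^0\to H^1(\End\cE_\xi)$ has as its annihilator, under Serre duality, the endomorphisms of $\cE_\xi$ preserving the filtration.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathfrak n\subset\mathcal End\,\cG_0$ be the sheaf of endomorphisms that strictly lower the slope. Then $H^0(\mathfrak n)=0$ and $H^1(\mathfrak n)=R^0$. Cover $E$ by two affine open sets $O_1,O_2$, and lift a basis of each $\Ext^1(\cE_j,\cE_i)$ to \v Cech cocycles. This gives
\[\Gamma(O_1\cap O_2,\mathfrak n)=\Gamma(O_1,\mathfrak n)\oplus\Gamma(O_2,\mathfrak n)\oplus R^0,\]
for both algebraic and holomorphic sections. Define $\cE_\xi$ by the transition function $1+\xi$. Then (2) is clear.

A filtered bundle as in (1) splits over $O_1$ and $O_2$, so it has a transition function in $1+\Gamma(O_1\cap O_2,\mathfrak n)$. Apply the decomposition above inductively, in order of increasing difference of slopes. We find unique changes of splitting which bring the transition function to the form $1+\xi$. Each step is holomorphic in parameters, and (1) follows.

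Let $\mathfrak n_\xi$ be the sheaf of endomorphisms of $\cE_\xi$ that strictly lower the filtration. The Kodaira--Spencer map factors through $R^0\to H^1(\mathfrak n_\xi)$, which is bijective because it is so on the graded pieces. The orthogonal of $\mathfrak n_\xi$ for the trace form is the sheaf of endomorphisms preserving the filtration. This proves (3).
\end{proof}

Let $\Bun_\lambda$ be the fibre over $\lambda$ of the determinant map from the stack of rank $r$ bundles to $\Pic E$. It is smooth, and its tangent space is the trace-free part of $H^1(\End)$, that is, the annihilator of the scalars. Put
\[\widetilde\cB=R^0\times_{\Bun_\lambda}R^\infty,\qquad G=(G^0\times G^\infty)/\C^*.\]
So $\widetilde\cB$ is the scheme of triples $(\xi_0,\xi_\infty,\cE_{\xi_0}\cong\cE_{\xi_\infty})$, and $\cB=\widetilde\cB/G$ as a set. Part (3) of the lemma immediately gives the following.

\begin{cor}\label{transverse}
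The map $R^0\to\Bun_\lambda$ is smooth at every representation whose automorphisms are scalar. The scheme $\widetilde\cB$ is smooth at every doubly filtered bundle whose automorphisms are scalar.
\end{cor}

\subsection{$q$-difference modules}\label{preModules}
For $q\in\C^*$ let $A_q$ be the algebra generated by $x^{\pm1},y^{\pm1}$ with the relation $yx=qxy$, and write $\sigma f(x)=f(qx)$. A \emph{$q$-difference module} is an $A_q$-module which is free of finite rank over $\C[x^{\pm1}]$. In a basis, $y$ acts as $\Phi\sigma$ for an invertible matrix $\Phi$.

The monomials $t_i=x^{\alpha_i}y^{\beta_i}$ and $z_i=x^{-e_i}y^{r_i}$ satisfy $z_it_i=qt_iz_i$, and together with their inverses they generate $A_q$. Given $c_i\in\C^*$, we define a module
\[F_i=\C[t_i^{\pm1}],\qquad z_i\cdot t_i^k=c_iq^kt_i^k.\]
Here $x$ and $y$ shift the exponent $k$ by $r_i$ and $e_i$, and multiply by a monomial in $q,c_i$. So $F_i$ is a $q$-difference module with basis $t_i^k$, $0\le k<|r_i|$. The matrix of $y$ is monomial, with determinant
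\begin{equation}\label{delta}
\delta_ix^{\pm e_i},\qquad \delta_i=(-1)^{r_i-1}q^{n_i}c_i^{\pm1}.
\end{equation}
Here $\pm$ is the sign of $r_i$, and $n_i\in\Z$. (The sign of $\delta_i$ and the power of $c_i$ can be computed at $q=1$, where $y^{r_i}=c_ix^{e_i}$.) We call $\tau=(q,c)$ \emph{nonresonant} if $\prod c_i^{p_i'}\notin\pm q^{\Z}$ for all $p'\in\Pi$.

The automorphism $(x,y)\mapsto(x^{-1},y^{-1})$ of $A_q$ exchanges $x=0$ with $x=\infty$ and changes the sign of the $\rho_i$. We therefore give local definitions and arguments only at $0$.

Let $\Phi_0$ be the matrix of $y$ on $F_0=\bigoplus_{i\in I_0}F_i^{\oplus p_i}$. Give $x$ weight $1$ and the basis vector $t_i^k$ weight $k/r_i\in[0,1)$. If $v_s$ is the weight of the $s$-th basis vector, the \emph{order} of a matrix $h$ is
\[\ord h=\min_{s,s'}(\ord_x h_{ss'}+v_s-v_{s'}).\]
We divide matrices into blocks $(\mu,\mu')$, according to the slopes of the rows and of the columns. The matrix $\Phi_0$ is block diagonal, and its block $(\mu,\mu)$ is homogeneous of order $\mu$. For $\mu\ne\mu'$ the operator
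\begin{equation}\label{operator}
h\mapsto h\Phi_0-\Phi_0\sigma(h)
\end{equation}
on the block $(\mu,\mu')$ is a difference of two homogeneous bijections of different degrees. So over $\C((x))$ it is bijective, and its inverse lowers orders by at most $\overline\mu=\max|\mu_i|$. We fix an integer $K\ge\overline\mu+2$.

Let $\Lambda$ be a free $\C[[x]]$-module of rank $r$, with a $\sigma$-semilinear bijection $y$ of $\Lambda[1/x]$. We call $\Lambda$ \emph{admissible} if $\Lambda=\bigoplus_{i\in I_0}\Lambda_i$, where
\begin{itemize}
\item $\Lambda_i$ is preserved by $t_i$ and $z_i^{\pm1}$, and is free of rank $p_i$ over $\C[[t_i]]$;
\item $z_i$ acts on $\Lambda_i/t_i\Lambda_i$ as the scalar $c_i$.
\end{itemize}

\begin{lem}\label{formal}
There is an integer $N_0$, depending only on the seed, with the following property. Let $\tau$ be nonresonant, and let $q$ have order $N$ with $N_0\le N\le\infty$. Then $\Lambda$ is admissible if and only if the matrix of $y$ in some basis is congruent to $\Phi_0$ modulo $x^K$. In this case $\Lambda_i$ has a $\C[[t_i]]$-basis on which $z_i$ acts as $c_i$ modulo $t_i^N$. In particular, if $N=\infty$ then $\Lambda$ is isomorphic to the standard lattice in the completion of $F_0$.
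\end{lem}
\begin{proof}
Let $\Lambda$ be admissible. The change of basis $1+t_i^kA$ on $\Lambda_i$ adds $c_i(q^k-1)A$ to the coefficient of $t_i^k$ in the matrix of $z_i$, and leaves the lower coefficients alone. So we can remove the coefficients with $0<k<N$. Multiply the resulting basis by $t_i^k$ for $0\le k<r_i$, to get a basis over $\C[[x]]$. On it $y$ acts by $\Phi_0$, with an error in $t_i^{N+e_i}\Lambda_i$. This is contained in $x^K\Lambda_i$ once $N\ge r_iK+|e_i|$.

Conversely, let $\Phi=\Phi_0+\Delta$ with $\Delta\equiv0$ modulo $x^K$, so that $\ord\Delta>\overline\mu+1$. We look for $h$ with zero diagonal blocks, and $\Delta'$ block diagonal, such that $\Phi\,\sigma(1+h)=(1+h)(\Phi_0+\Delta')$. This means
\[\Delta'=[\Delta+\Delta\sigma(h)]_{\rm diag},\qquad h\Phi_0-\Phi_0\sigma(h)=[\Delta+\Delta\sigma(h)]_{\rm off}-h\Delta'.\]
Inverting \eqref{operator} turns this into a fixed point problem for an $x$-adic contraction. The solution has $\ord h>1$ and $\ord\Delta'>\overline\mu+1$. So we may assume $\Phi$ is block diagonal.

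Consider the block of the ray $\rho_i$. Every monomial in $x,y$ acts on it with the same leading term, for the weight filtration, as on $F_0$. Thus $t_i$ raises weights by exactly $1/r_i$, and the block is free over $\C[[t_i]]$. The operator $z_i$ preserves the block, and modulo $t_i$ it is diagonal, with eigenvalue $c_j$ of multiplicity $p_j$ for each $j$ with $\rho_j=\rho_i$. Finally $c_jq^k\ne c_{j'}$ for $j\ne j'$, so changes of basis $1+t_i^kA$ successively remove all entries of $z_i$ linking different eigenvalues.
\end{proof}

\subsection{The family of moduli spaces}\label{preFamily}
A \emph{$\tau$-module} is a vector bundle $\cV$ of rank $r$ on $\PP^1$, with a $q$-difference module structure on $F=\Gamma(\C^*,\cV)$, whose completions at $0$ and $\infty$ are admissible.

On an admissible lattice, the determinant of $y$ has the same leading term as $\det\Phi_0$. Let $u$ generate $\det\cV$ over $\PP^1\setminus\{\infty\}$, so that $x^{\deg\cV}u$ generates it near $\infty$. Then $yu$ is a monomial times $u$. Computing this monomial at both ends with \eqref{delta}, and using $\sum p_ir_i=0$, we get
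\begin{equation}\label{detRel}
\prod_i(-c_i)^{p_i}=q^{\,n_0-\deg\cV},
\end{equation}
for an integer $n_0$ depending only on the seed. Our parameter space is
\[\cT=\Big\{(q,c)\in(\C^*)^{n+1}:\prod_i(-c_i)^{p_i}=q^{n_0}\Big\}.\]
Since $\gcd(p_i)=1$, both $\cT$ and its fibres over the $q$-line are irreducible.

\begin{lem}\label{simple}
Let $\tau$ be nonresonant. Then the module $F$ underlying a $\tau$-module has no nonzero proper submodule which is saturated over $\C[x^{\pm1}]$. A nonzero morphism between $\tau$-modules of degree $0$ is an isomorphism. The splitting types of $\tau$-modules of degree $0$ lie in a finite set independent of $\tau$.
\end{lem}
\begin{proof}
Let $F'$ be such a submodule. Its completion at $0$ has a filtration whose subquotients are submodules of the $\Lambda_i[1/x]$. Each of them meets $\Lambda_i$ in an admissible lattice, of some rank $p_i'\le p_i$ over $\C[[t_i]]$. The same holds at $\infty$. The leading coefficient of $\det y$ is multiplicative in exact sequences, and is independent of the lattice up to $q^{\Z}$. So the proof of \eqref{detRel} gives $\prod(-c_i)^{p_i'}\in q^{\Z}$ with $p'\in\Pi$, a contradiction.

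A nonzero morphism is therefore injective. Its determinant is a nonzero section of a line bundle of degree $0$, so it is invertible.

Finally $y$ defines a map $\sigma^*\cV\to\cV(K\cdot0+K\cdot\infty)$. If two consecutive degrees in the splitting of $\cV$ differed by more than $2K$, the summands above the gap would give a saturated submodule.
\end{proof}

\begin{prop}\label{family}
There are a dense open set $\cT^\circ\subset\cT$ and a separated algebraic space $\cY\to\cT^\circ$ of finite type, with reduced fibres, such that the following hold.
\begin{enumerate}
\item Let $\tau\in\cT^\circ$ be nonresonant, with $q$ of order at least $N_0$. Then the points of $\cY_\tau$ are the isomorphism classes of $\tau$-modules of degree $0$. Locally in the analytic topology $\cY_\tau$ carries a tautological family. Every holomorphic family over a reduced complex space defines a holomorphic map to $\cY_\tau$.
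\item If one fibre is empty, or irreducible, or smooth, then so are all. In the last case $\cY\to\cT^\circ$ is smooth and is a $C^\infty$ fibre bundle.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{simple} we can fix $\nu$ such that $H^1(\cV(\nu-1))=0$ for all the bundles concerned. Consider the data of a point of $\cT$, a bundle $\cV$ of rank $r$ and degree $0$ with this vanishing, a projective basis of $H^0(\cV(\nu))$, and operators $y^{\pm1}$ with poles of order at most $K$ at $0$ and $\infty$. These form a scheme of finite type over $\cT$, with an action of a projective linear group $P$.

By Lemma \ref{formal}, admissibility at $0$ says that the jet of $\Phi$ modulo $x^K$ lies in the orbit of $\Phi_0$ under the algebraic group $\GL_r(\C[x]/x^{2K})$. Impose this jet condition and its analogue at $\infty$. They define a constructible set $W$ which is locally closed in each geometric fibre over $\cT$. After shrinking $\cT$ we may assume that $W$ is a locally closed subscheme with reduced fibres.

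A very general $\tau$ is nonresonant with $q$ of infinite order, and then $P$ acts freely on $W_\tau$ by Lemma \ref{simple}. The action is also proper. Indeed, take two families over $\C[[u]]$ and an isomorphism between them over $\C((u))$. After multiplication by a power of $u$, it extends to a morphism which is nonzero at $u=0$. By Lemma \ref{simple} this extension is an isomorphism.

Everything is defined over $\mathbb Q$, so the action is free and proper on the geometric generic fibre. It is then free and proper over a dense open set $\cT^\circ$, and we put $\cY=W/P$. Part (1) follows from the construction.

The three properties in (2) are constructible, so they are constant after shrinking $\cT^\circ$. In the smooth case, compactify $\cY$ over $\cT^\circ$ using Nagata's theorem for algebraic spaces \cite{clo}, and resolve the singularities so that the boundary has simple normal crossings. After shrinking again, the compactification and all its boundary strata are smooth over $\cT^\circ$. Now apply Ehresmann's theorem.
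\end{proof}

\section{Main results}\label{main}
We first describe the fibres of $\cY$ at roots of unity. Let $q$ have odd order $N\ge N_0$, let $\tau=(q,c)\in\cT^\circ$ be nonresonant, and put $\gamma_i=c_i^N$. Then $\gamma$ satisfies the conditions of section \ref{preCurves}. The centre of $A_q$ is the ring of functions on the torus with coordinates $X=x^N$, $Y=y^N$, and $A_q$ is an Azumaya algebra of degree $N$ over it. Since $N$ is odd, $t_i^N=T_i$ and $z_i^N=Z_i$.

We extend $A_q$ over $S$, in the analytic topology. Near $\ell_i$ there is a branch $Z_i^{1/N}$ equal to $c_i$ on $\ell_i$. Let $\cW_i$ be the trivial bundle with basis $\varepsilon_0,\dots,\varepsilon_{N-1}$ on this neighbourhood, and set
\[z_i\varepsilon_j=q^jZ_i^{1/N}\varepsilon_j,\qquad t_i\varepsilon_j=\varepsilon_{j+1}\ \ (j<N-1),\qquad t_i\varepsilon_{N-1}=T_i\varepsilon_0.\]
Away from $\ell_i$ this identifies $A_q$ with $\mathcal End\,\cW_i$. Gluing, we obtain a holomorphic Azumaya algebra $\cA$ on $S$, which contains $t_i$ and $z_i^{\pm1}$ near $\ell_i$.

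\begin{lem}\label{split}
The pullback of $\cA$ to the universal curve $\cC\to H_\gamma$ is isomorphic to $\mathcal End\,\cW$, for a holomorphic vector bundle $\cW$ of rank $N$.
\end{lem}
\begin{proof}
The obstruction lies in $H^2(\cC,\cO^*)$ and is pulled back from $S$. Its image in $H^3(\cC,\Z)$ vanishes by \eqref{H3}, so it comes from $H^2(\cC,\cO)$. This group is zero, because $\cC$ is proper of relative dimension one over the Stein manifold $H_\gamma$.
\end{proof}

\begin{prop}\label{rootProp}
There is a holomorphic bijection $J_\gamma\to\cY_\tau$.
\end{prop}
\begin{proof}
Given $C\in H_\gamma$ and a torsion-free sheaf $\cL$ of rank one on $C$, form the $\cA$-module $\cF=\cL\otimes\cW|_C$. The map $X\colon C\to\PP^1$ is finite of degree $r$. The element $x$ acts on $X_*\cF$ away from $X=\infty$, and $x^{-1}$ acts away from $X=0$. Since $x^N=X$, it follows that $X_*\cF$ is the pushforward of a vector bundle $\cV$ of rank $r$ on the $x$-line. The operator $y$ acts on $\cV$ over $\C^*$ and is meromorphic at $0$ and $\infty$. By GAGA it is algebraic.

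The completion of $\cV$ at $0$ is the sum over $i\in I_0$ of the completions $\Lambda_i$ of $\cF$ along $C\cap\ell_i$. Near these points $\cF\cong\cL\otimes\cW_i$, so
\begin{equation}\label{eigen}
\Lambda_i=\bigoplus_{j=0}^{N-1}t_i^j\Lambda_i',
\end{equation}
where $\Lambda_i'$ is the completion of $\cL$. This is free over $\C[[T_i]]$ of rank $C\cdot\ell_i=p_i$, so $\Lambda_i$ is free of rank $p_i$ over $\C[[t_i]]$. On $\Lambda_i/t_i\Lambda_i=\Lambda_i'/T_i\Lambda_i'$ the operator $z_i$ acts as $(\gamma_i+T_iw_i)^{1/N}$, that is, as $c_i$. Thus $\cV$ is a $\tau$-module.

By \eqref{detRel} its degree is divisible by $N$. Also $\chi(\cV)=N\chi(\cL)+\deg\cW|_C$, and the last term does not depend on $C$. So exactly one value of $\chi(\cL)$ gives $\deg\cV=0$, and we use it to define $J_\gamma$. The construction works in flat families, and gives a holomorphic map $J_\gamma\to\cY_\tau$.

We now construct the inverse on points. Given a $\tau$-module, regard $F$ as a coherent sheaf of pure dimension one on the torus. By Lemma \ref{formal}, the operator $Z_i=z_i^N$ acts on $\Lambda_i$ as $\gamma_i$ modulo $T_i=t_i^N$. Hence $w_i$ preserves $\Lambda_i$. So $\Lambda_i$ is a module over $\C[w_i][[T_i]]$ which is finite and free over $\C[[T_i]]$. It follows that every branch of the support of $F$ over $X=0$ or $X=\infty$ converges to a point of some $\ell_i$. The lattices $\Lambda_i$ then extend $F$ to a coherent sheaf $\cF$ of pure dimension one on $S$, with complete support.

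The operator $z_i/Z_i^{1/N}$ on $\Lambda_i$ has $N$-th power $1$, and acts as $q^k$ on $t_i^k\Lambda_i/t_i^{k+1}\Lambda_i$. Its eigenspace decomposition therefore has the form \eqref{eigen}, with $\Lambda_i'$ the eigenspace for $1$. This says that $\Lambda_i=\Lambda_i'\otimes\cW_i$, so $\cF$ is an $\cA$-module.

Locally, then, $\cF$ is a sum of $N$ copies of one pure sheaf, and its fundamental cycle is $NC$ for an effective divisor $C$. The restriction of $\cF$ to $\ell_i$ is $\Lambda_i/T_i\Lambda_i$, of length $Np_i$. Hence $C\in H_\gamma$, and $C$ is integral. A pure sheaf of generic length one along $C$ is an $\cO_C$-module. So $\cF=\cL\otimes\cW|_C$, where $\cL=\mathcal Hom_{\cA}(\cW|_C,\cF)$ is torsion-free of rank one. The two constructions are inverse to each other.
\end{proof}

Next let $\tau\in\cT^\circ$ be nonresonant with $|q|<1$, and put $E=\C^*/q^{\Z}$. A $q$-difference module $F$ is an equivariant bundle on $\C^*$, so it descends to a bundle $\cE(F)$ on $E$. In rank one, with $y=\delta x^e\sigma$, this is a line bundle of degree $e$, determined by the class of $\delta$ in $E$.

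We take $\cE_i=\cE(F_i)$. By \eqref{delta} it has rank $|r_i|$ and slope $\mu_i$. After extracting an $|r_i|$-th root of $x$ and rescaling the basis, the matrix of $y$ becomes a monomial times a constant matrix. So $\cE_i$ is semistable, and it is stable because its rank and degree are coprime. The requirements of section \ref{preQuivers} follow from nonresonance and the equation of $\cT$.

Conversely, a stable bundle of given rank and degree is determined by its determinant \cite{atiyah}. So all data $(E,\cE_i)$ arise from some $(q,c)$ with $\prod(-c_i)^{p_i}\in q^{\Z}$. Multiplying the $c_i$ by powers of $q$, we can arrange that $(q,c)\in\cT$. We call the data \emph{very general} if they come from a very general point of $\cT$.

The next two lemmas are classical for a single module \cite{sauloy,vdpr}. We need the first one with parameters, and we include both proofs. Write
\[\Psi(h)=\Phi_0\,\sigma(h)\,\Phi_0^{-1}.\]
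On the block $(\mu,\mu')$ this operator is homogeneous of degree $\mu-\mu'$. Call a matrix \emph{upper} if it is supported on the blocks with $\mu<\mu'$.

\begin{lem}\label{converge}
Consider a holomorphic family of $\tau$-modules over a reduced complex space. Locally on the base there is a holomorphic basis of $\cV$ near $x=0$ in which the matrix of $y$ is $\Phi_0+U$, with $U$ upper.
\end{lem}
\begin{proof}
For matrices holomorphic in the parameters and in $0<|x|<\epsilon\le1$, use the norm
\[\|h\|=\max_{s,s'}\ \sup|h_{ss'}|\,|x|^{v_s-v_{s'}-\kappa}.\]
On the blocks with $\mu\ge\mu'$ we have $\|\Psi(h)\|\le\mathrm{const}\cdot|q|^\kappa\|h\|$, with a constant independent of $\kappa$ and $\epsilon$. Fix $\kappa\ge\overline\mu+1$ so large that $\Psi$ has norm at most $1/2$ on these blocks.

By Lemma \ref{formal} with $N=\infty$, every jet of $\Phi$ lies in the orbit of the corresponding jet of $\Phi_0$. Orbit maps have local holomorphic sections, and the base is reduced. So we may assume that $\Phi=\Phi_0+\Delta$ with $\ord\Delta\ge\kappa+\overline\mu+1$.

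We solve $\Phi\,\sigma(1+h)=(1+h)(\Phi_0+U)$, with $U$ upper and $h$ supported on the blocks with $\mu\ge\mu'$. Setting $\Xi=\Delta+\Delta\sigma(h)-hU$, the equations are
\[h=(1-\Psi)^{-1}[\Xi\,\Phi_0^{-1}]_{\mu\ge\mu'},\qquad U=[\Xi]_{\mu<\mu'}.\]
On the ball $\|h\|,\|U\|\le1$, the right hand sides have order at least $\kappa+1$. Their norms and Lipschitz constants are $O(\epsilon)$, locally uniformly on the base. For small $\epsilon$ there is a fixed point.
\end{proof}

\begin{lem}\label{tails}
Let $\mu<\mu'$. Consider the space of germs of blocks $(\mu,\mu')$ which are holomorphic on a punctured disc, modulo those which are meromorphic at $0$. The operator \eqref{operator} is bijective on this space.
\end{lem}
\begin{proof}
It is enough to show that $1-\Psi^{-1}$ is bijective. Expand in the matrices with a single nonzero entry, equal to a power of $x$. The operator $\Psi^{-1}$ takes such a matrix of order $\nu$ to one of order $\nu+\mu'-\mu$, multiplied by a scalar of modulus at most $\mathrm{const}\cdot|q|^{-\nu}$.

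For any $\nu_0$, our space consists of the series supported in orders $\nu\le-\nu_0$ for which all the norms $\sum|h_\nu|\varrho^{-\nu}$, $\varrho\ge1$, are finite, modulo the finite sums. Truncate $\Psi^{-1}$ to this range of orders. For $\nu_0$ large, it has norm at most $1/2$ for every $\varrho$. It is also locally nilpotent on finite sums. Hence $1-\Psi^{-1}$ is invertible both on the series and on the finite sums.
\end{proof}

\begin{prop}\label{rhProp}
The scheme $\widetilde\cB$ is smooth. There are a holomorphic principal $G$-bundle $\widetilde\cY_\tau\to\cY_\tau$ and a $G$-equivariant holomorphic bijection $\widetilde\cY_\tau\to\widetilde\cB$.
\end{prop}
\begin{proof}
In the basis of Lemma \ref{converge}, the basis vectors of slope at most $\mu$ span a submodule. These submodules define a filtration of $\cE(F)$ of type $\cG_0$. The filtration is independent of the basis: since \eqref{operator} is injective, there are no nonzero maps between formal modules of different slopes. Similarly we get a filtration of type $\cG_\infty$. We claim that this is an equivalence from $\tau$-modules of degree $0$ to doubly filtered bundles, taking isomorphisms as morphisms. (Compare \cite{bvdp} Theorem 1.1.)

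An isomorphism of doubly filtered bundles is a holomorphic isomorphism $\varphi$ over $\C^*$ commuting with $y$. In the bases of Lemma \ref{converge} it is block triangular, and satisfies
\[\varphi\,(\Phi_0+U)=(\Phi_0+U')\,\sigma(\varphi).\]
Its diagonal part is a graded automorphism of $\cG_0$, so it is a constant element of $G^0$. The equation expresses the image under \eqref{operator} of any other block in terms of blocks closer to the diagonal. By Lemma \ref{tails} and induction, $\varphi$ is meromorphic at $0$.

Both completions are standard by Lemma \ref{formal}. The automorphisms of $F_0\otimes\C((x))$ are the elements of $G^0$: they preserve slopes, and for a given slope they commute with $t_i$ and $z_i$, so they are constant by nonresonance. Thus $\varphi$ identifies the lattices. The same holds at $\infty$, and $\varphi$ is an isomorphism of $\tau$-modules by GAGA.

Now pull back a doubly filtered bundle to $\C^*$. The first filtration splits holomorphically there, so $y$ has matrix $\Phi_0+U$, with $U$ upper and holomorphic on $\C^*$. By Lemma \ref{tails}, successive unipotent changes of basis on a punctured disc make $U$ meromorphic at $0$. Since \eqref{operator} is bijective over $\C((x))$, the resulting formal module is isomorphic to $F_0\otimes\C((x))$. The standard lattice in it extends our bundle over $0$. Doing the same at $\infty$, we get a $\tau$-module inducing the given filtrations. It has degree $0$ by \eqref{detRel}. This proves the claim.

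By Lemma \ref{simple} all automorphisms are scalar, so $\widetilde\cB$ is smooth by Corollary \ref{transverse}. Let $\widetilde\cY_\tau$ be the set of isomorphism classes of $\tau$-modules of degree $0$, with identifications of the two associated graded bundles with $\cG_0$ and $\cG_\infty$. The claim and Lemma \ref{filtered}(1) give an equivariant bijection $\widetilde\cY_\tau\to\widetilde\cB$. Lemma \ref{converge}, applied to local tautological families, gives local sections of $\widetilde\cY_\tau\to\cY_\tau$, any two of which differ by a holomorphic map to $G$. They make $\widetilde\cY_\tau$ a holomorphic principal bundle. The bijection is holomorphic by Lemma \ref{filtered}(1).
\end{proof}

\begin{thm}\label{mainThm}
Fix a seed. Let $(E,\cE_i)$ be very general, and let $\gamma\in\Gamma$ be general. Then the moduli space $\cB$ of doubly filtered bundles and the relative compactified Jacobian $J_\gamma$ are complex manifolds. They are biholomorphic to two fibres of the smooth family $\cY\to\cT^\circ$, and they are diffeomorphic.

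In particular, $\cB$ is nonempty if and only if $H_\gamma$ is. In that case $\cB$ is connected of dimension $2g$, and there is a proper $C^\infty$ surjection $\cB\to\C^g$ whose general fibre is a torus of real dimension $2g$.
\end{thm}
\begin{proof}
We use the standard fact that a holomorphic bijection from a reduced irreducible complex space onto a complex manifold is biholomorphic (see \cite{gr}).

The image of $\cT^\circ$ in the $q$-line is cofinite. So it contains a root of unity $\zeta$ of odd order $N\ge N_0$. The nonresonant points of $\cT^\circ$ over $\zeta$ form a dense open subset of the fibre $\cT_\zeta$. The map $c\mapsto c^N$ takes $\cT_\zeta$ onto $\Gamma$. Hence a general $\gamma$ comes from a nonresonant point $\tau'=(\zeta,c)\in\cT^\circ$.

If $J_\gamma$ is empty then so are all fibres of $\cY$, by Propositions \ref{rootProp} and \ref{family}, and so is $\cB$, by Proposition \ref{rhProp}. Otherwise $J_\gamma$ is irreducible. Then $\cY_{\tau'}$ is irreducible by Proposition \ref{rootProp}, and so is every fibre.

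Let $\tau$ be the point defining $(E,\cE_i)$. Since $G$ is connected, $\widetilde\cY_\tau$ is reduced and irreducible. The bijection of Proposition \ref{rhProp} is therefore biholomorphic. Thus $\cY_\tau$ is smooth, $G$ acts freely and properly on $\widetilde\cB$, and the quotient manifold $\cB$ is biholomorphic to $\cY_\tau$.

By Proposition \ref{family}, all fibres are now smooth, and $\cY$ is a $C^\infty$ fibre bundle over the connected base $\cT^\circ$. In particular $\cY_{\tau'}$ is smooth, so $J_\gamma\to\cY_{\tau'}$ is biholomorphic too. The last assertions hold for $J_\gamma$ by section \ref{preCurves}.
\end{proof}

We turn to quivers. Let $\rho_1,\dots,\rho_l$ be primitive vectors in an open half-plane, not all equal, and choose coordinates with all $r_i>0$. Let $Q$ be the quiver with $\det(\rho_i,\rho_j)$ arrows from $j$ to $i$ whenever this number is positive. Take any dimension vector $d$ with all $d_i>0$, and write
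\[\sum_i d_i\rho_i=k\rho,\qquad \rho\text{ primitive},\ k\ge1.\]
We use the slope $\mu(d')=\sum d_i'e_i/\sum d_i'r_i$, and denote by $\cM^s_Q(d)$ the moduli space of stable representations. It is smooth, and it is projective if $k=1$. For the bipartite quivers of the Introduction and for $K(m)$, this is the usual notion of stability.

We form a seed from the $\rho_i$, with multiplicities $d_i$, and $k$ copies of $-\rho$, with multiplicity $1$. Then $Q^0=Q$, and $\cG_\infty$ is a sum of $k$ distinct stable bundles of slope $\mu(d)$. The curves of $H_\gamma$ cross the divisor of $-\rho$ at $k$ marked points. For $k=1$ the position of this point is determined by the others. Parameters are chosen as in Theorem \ref{mainThm}.

\begin{cor}\label{quiverCor}
The representations $\xi$ with $\cE_\xi\cong\cG_\infty$ form a smooth locally closed subvariety $\cM^\circ\subset\cM^s_Q(d)$, which is diffeomorphic to $J_\gamma$. If $k=1$ then $\cM^\circ$ is affine, and is the complement of an anticanonical divisor $\Theta$.
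\end{cor}
\begin{proof}
Suppose $\cE_\xi\cong\cG_\infty$, and let $\xi'$ be a nonzero proper subrepresentation, of dimension vector $d'$. Then $\cE_{\xi'}$ is a subbundle of the polystable bundle $\cG_\infty$, so $\mu(d')\le\mu(d)$. If equality holds, $\cE_{\xi'}$ is a sum of some of the $\cE_j$ with $j\in I_\infty$. Comparing determinants then contradicts nonresonance. So $\xi$ is stable.

Here $R^\infty=0$, and $\widetilde\cB$ is a principal $G^\infty$-bundle over the locus $\{\xi:\cE_\xi\cong\cG_\infty\}$. This locus is locally closed, and it is smooth by Corollary \ref{transverse}. Hence $\cB=\cM^\circ$, and Theorem \ref{mainThm} applies.

Let $k=1$. Then $\cG_\infty$ is the only semistable bundle in $\Bun_\lambda$, and it is an open dense point. By Corollary \ref{transverse}, $\cM^\circ$ is open and dense in $\cM^s_Q(d)$. Choose a stable bundle $\cE'\not\cong\cG_\infty$ of the same rank and degree. Then $\Hom(\cE',\cE_\xi)=0$ if and only if $\cE_\xi\cong\cG_\infty$, because $\cE'$ maps nontrivially to every bundle of greater slope. So the complement of $\cM^\circ$ is the zero set of the canonical section of $\det R\Hom(\cE',\cE_\xi)^{-1}$.

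This section is a semi-invariant on $R^0$, so $\cM^\circ$ is affine. Its weight at the vertex $i$ is
\[-\chi(\cE',\cE_i)=\sum_jd_j\det(\rho_i,\rho_j)=\sum_{j\to i}d_j-\sum_{i\to j}d_j,\]
where the last two sums are over arrows. This is the weight of $\det R^0$, which descends to the anticanonical bundle.
\end{proof}

\begin{cor}\label{gwCor}
If $k=1$ then $\chi(\Theta)=0$, and
\begin{equation}\label{count}
\chi(\cM^s_Q(d))=\chi(J_\gamma)=\sum_{C\in H_\gamma\ \mathrm{rational}}\chi(\overline{\operatorname{Jac}}\,C).
\end{equation}
\end{cor}
\begin{proof}
The compactified Jacobian of an integral curve has Euler characteristic zero unless the curve is rational \cite{beau}. There are finitely many rational curves in $H_\gamma$, because a complete rational curve cannot move on a surface with trivial canonical bundle. This gives the second equality. By Corollary \ref{quiverCor} it remains to show that $\chi(\cM^s_Q(d))=\chi(\cM^\circ)$. We use an alternating sum of the kind which resolves the Harder--Narasimhan recursion in \cite{reinhn}.

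For a subsheaf $\cF\subset\cE_\xi$ put $f(\cF)=\deg\cF-\mu(d)\operatorname{rk}\cF$. Let $\Fl_s$ parametrize stable representations $\xi$, up to isomorphism, together with a chain
\[\cF_1\subsetneq\dots\subsetneq\cF_s\subset\cE_\xi,\qquad f(\cF_j)>0\ \text{ for all }j.\]
The degrees of the $\cF_j$ are bounded. So $\Fl_s$ is a finite union of relative flag Quot schemes over $\Fl_0=\cM^s_Q(d)$. It is projective, and it is empty for large $s$.

For $s\ge1$ we claim that $\det\cF_1\colon\Fl_s\to\Pic E$ is smooth. On a curve, the map from the stack of chains to the product of the stacks of their subquotients is smooth. The determinant map is smooth at any nonzero coherent sheaf, since its differential is Serre dual to the inclusion of the scalars. So the determinants of the $s+1$ subquotients define a smooth map to $(\Pic E)^{s+1}$. After fixing their product to be $\lambda$, the first determinant is still a smooth map. Pulling back along the smooth map of Corollary \ref{transverse} proves the claim. Thus $\Fl_s$ is a union of fibre bundles over $E$, and
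\[\chi(\cM^s_Q(d))=\sum_{s\ge0}(-1)^s\chi(\Fl_s).\]

We evaluate the sum fibrewise. If $\cE_\xi$ is semistable, there is only the empty chain, which contributes $1$. Otherwise choose a subsheaf $\cF^*$ maximizing $f$. If $f(\cF)>0$ then
\[f(\cF\cap\cF^*)=f(\cF)+f(\cF^*)-f(\cF+\cF^*)>0.\]
So we can define an involution on chains as follows. If all terms lie in $\cF^*$, insert or delete $\cF^*$ at the end. If not, let $\cF_j$ be the first term not contained in $\cF^*$, and insert or delete $\cF_j\cap\cF^*$ just before it. This involution is constructible and changes $s$ by one, so the fibre contributes $0$. The sum is therefore $\chi(\cM^\circ)$.
\end{proof}

\begin{exa}
Take $l_1$ copies of one vector of a basis of $\Z^2$ and $l_2$ copies of the other, so that $Q=K(l_1,l_2)$. For coprime $a,b$ we have $k=1$, and the toric surface is $\PP(a,b,1)$. The two corollaries give \eqref{slogan}. The curves are integral and cross the third divisor transversally at a smooth point. By \cite{cgkt} Section 1, such a rational curve $C$ contributes to $N_{a,b}[(P_a,P_b)]$ the length of the space of genus zero stable maps onto $C$. This length is $\chi(\overline{\operatorname{Jac}}\,C)$ by \cite{fgs}. So \eqref{count} recovers \eqref{KronGW}, without wall-crossing.
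\end{exa}

\begin{exa}
For $K(m)$ with coprime dimensions $a$ at the source and $b$ at the sink, take $\rho_1=(1,0)$ and $\rho_2=(\kappa,m)$, with $\kappa>0$ prime to $m$. Then $b\rho_1+a\rho_2$ is primitive when $b+a\kappa$ is prime to $m$. Such a $\kappa$ exists unless $m$ is even and $a,b$ are both odd. That is, it exists exactly when the dimension $mab-a^2-b^2+1$ is even. For instance the sixfold $\cM^s_{K(3)}(2,3)$, minus an anticanonical divisor, is diffeomorphic to a family of compactified Jacobians of genus $3$ curves over $\C^3$.
\end{exa}

\begin{exa}
Take $K(2g+1)$ with dimension vector $(1,1)$, and $\kappa=1$. The moduli space is the space $\PP^{2g}$ of extensions of a line bundle of degree $2g+1$ by one of degree $0$. The divisor $\Theta$ is swept out by the $g$-secant $(g-1)$-planes of the elliptic normal curve $E\subset\PP^{2g}$. So the complement of this hypersurface is diffeomorphic to the relative compactified Jacobian of the hyperelliptic family
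\[Y^2+(1+u_1X+\dots+u_gX^g)\,Y+X^{2g+1}=0,\qquad u\in\C^g.\]
For $g=1$ this compares the complement of a plane cubic with an elliptic surface having three nodal fibres, as in \cite{cjl}.
\end{exa}

\section{Connection with doubly periodic monopoles}\label{monopoles}
Nothing in this section is used above, and the expectations described here are not proved.

A seed also describes the asymptotics of monopoles on the product of a two-torus and a line \cite{cw}. Their moduli space is expected to be hyperk\"ahler, and Mochizuki's correspondence \cite{moch} describes its points as sheaves on spectral curves in one complex structure, and as $q$-difference modules in the others. From this point of view \eqref{slogan} should be a hyperk\"ahler rotation. Bousseau \cite{bout} proposed a rotation of the underlying surface as a heuristic reason for correspondences between sheaves and curves. Corollary \ref{quiverCor} suggests that the moduli spaces themselves are rotations of each other.

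Two questions follow. The first is whether Mochizuki's bijection is a diffeomorphism isotopic to one of ours, which would make the curve attached to a representation canonical. The second is whether the torus fibration $\cM^s_Q(d)\setminus\Theta\to\C^g$ can be made special Lagrangian, as it can for del Pezzo surfaces \cite{cjl}. The Euler characteristic of a quiver moduli space would then be carried by the most degenerate fibres of an SYZ fibration, one for each rational curve of the tropical vertex.

\end{document}
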